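\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem*{clm}{Claim}
\theoremstyle{remark}
\newtheorem{rmrk}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title[Uniqueness of tangent flows in dimension one]
{An epiperimetric inequality approach to the uniqueness of tangent flows for one-dimensional Brakke flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a one-dimensional integral Brakke flow, in any codimension, has only one backward tangent flow at each point. Nothing is assumed about multiplicities or junctions, and the limit may be noncompact. In particular, interior blowups of the network flow and of the curve shortening flow in $\R^n$ are unique. The proof has two main components: a decomposition of almost stationary $1$-varifolds into boundedly many almost geodesic arcs, which comes from an epiperimetric inequality, and an inequality of \L ojasiewicz type, with a logarithmic gain, for the Gaussian length.
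\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{S:intro}

\subsection{The problem and the standing assumptions}
Does a network of curves that moves by curvature have a well-defined shape at a singularity? We answer this question for Brakke's weak solutions \cite{Bra}, which allow arbitrary junctions, multiplicities and changes of topology.

Let $n\ge2$ and let $U\subset\R^n$ be open. A \emph{one-dimensional integral Brakke flow} in $U$ is a family of Radon measures $\mu_t$, $t_1<t<t_0$, with two properties. First, for a.e.\ $t$ the measure $\mu_t$ is the weight of an integral $1$-varifold with generalized curvature $H$, and $1+|H|^2$ is locally integrable for $d\mu_t\,dt$. Second, for $t'<t''$ and every nonnegative, compactly supported $C^1$ function $\zeta$,
\begin{equation}\label{brakke}
\int\zeta\,d\mu_t\Big|_{t=t'}^{t''}\le\int_{t'}^{t''}\!\!\int\big(\D_t\zeta+H\cdot\nabla\zeta-\zeta|H|^2\big)\,d\mu_t\,dt .
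\end{equation}
Examples are the curve shortening flow of immersed curves, the flow of networks with triple junctions away from their fixed endpoints \cite{MNPS}, and the flows in \cite{INS,KT}.

Given $x_0\in U$, the \emph{rescaled flow} at $(x_0,t_0)$ is
\[
\nu_\tau(A)=e^{\tau/2}\mu_t(x_0+e^{-\tau/2}A),\qquad t=t_0-e^{-\tau}.
\]
For a $1$-varifold $V$ with weight $\mu$ we set
\[
\rho(x)=e^{-|x|^2/4},\qquad F(V)=\int\rho\,d\mu,\qquad \vf=H+\tfrac12x^\perp .
\]
By Huisken's monotonicity formula \cite{Hui,Ilm,Whi}, the \emph{Gaussian length} $F$, suitably localized, decreases along $\nu_\tau$. Consequently every tangent flow at $(x_0,t_0)$ consists, for negative times, of the dilations of a \emph{shrinker}, that is, of an integral varifold with $\vf=0$. This argument leaves open whether different sequences of scales can produce different shrinkers.

\subsection{Main results}
Our principal theorem says that they cannot.

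\begin{theo}\label{T:main}
Let $\mu_t$ be a one-dimensional integral Brakke flow in $U\subset\R^n$ and let $x_0\in U$. Then $\nu_\tau$ converges to a Radon measure $\nu_\infty$ as $\tau\to\infty$. Hence all tangent flows at $(x_0,t_0)$ coincide for negative times. Moreover, there is $\beta>0$ such that for every $\zeta\in C^1_c(\R^n)$ and all large $\tau$,
\[
\Big|\int\zeta\,d\nu_\tau-\int\zeta\,d\nu_\infty\Big|\le C_\zeta(\log\tau)^{-\beta}.
\]
If $U=\R^n$, $t_1=-\infty$ and $\mu_t(B_r(x))\le\Lambda r$ for all $x,r,t$, then $\nu_\tau$ also converges as $\tau\to-\infty$.
\end{theo}

It is a consequence of the following inequality for a single time slice.

\begin{theo}\label{T:loj}
Given $n$, $\Lambda$ and $\Theta\ge0$, there is $\beta\in(0,1)$ with the following property. Let $V$ be an integral $1$-varifold in $B_R\subset\R^n$, $R\le\infty$, with $H\in L^2_{\rm loc}(\mu)$ and $\mu(B_r)\le\Lambda r$ for $1\le r<R$. If
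\[
0<\ve\le\beta,\qquad \int|\vf|^2\rho\,d\mu\le\ve^2,\qquad e^{-R^2/8}\le\ve,\qquad |F(V)-\Theta|\le\beta,
\]
then
\[
|F(V)-\Theta|\le\ve\,|\log\ve|^{-1-\beta}.
\]
\end{theo}

In a compact ambient space the same method gives a power, and it determines the long-time behavior.

\begin{theo}\label{T:closed}
Let $M$ be a closed real-analytic Riemannian manifold and let $L\ge0$. There is $\beta>0$ such that every integral $1$-varifold in $M$ whose curvature $h$ satisfies $\int|h|\,d\mu\le\ve\le\beta$, and whose length satisfies $|\mu(M)-L|\le\beta$, obeys $|\mu(M)-L|\le\ve^{1+\beta}$. Every one-dimensional integral Brakke flow in $M$ converges, as $t\to\infty$, to a stationary integral varifold, possibly zero.
\end{theo}

Earlier uniqueness theorems prescribe the type of the limit. Following Simon's method \cite{Sim}, uniqueness of multiplicity-one tangent flows was proved by Schulze \cite{Sch} for smooth compact shrinkers, by Colding and Minicozzi \cite{CM} for cylinders, and by Chodosh and Schulze \cite{CS} for asymptotically conical shrinkers. Fang and Han \cite{FH1,FH2} have recently treated smooth minimal cones and cylinders over them.

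For networks, uniqueness of the blowup is one of the open problems in \cite{MNPS}, where it is used as a hypothesis. The closest results are those of Tonegawa and Wickramasekera \cite{TW} on the static triple junction, and of Pluda and Pozzetta on nondegenerate compact blowups \cite{PP1} and on convergence near regular minimal networks \cite{PP2}. For smooth curves in $\R^n$ with a convex projection, uniqueness of tangent flows is studied by Sun \cite{Sun}. To our knowledge, no previous result covers general shrinkers with collapsed edges, higher multiplicity or noncompact ends. Theorem~\ref{T:main} bypasses the multiplicity-one conjecture for networks and does not prove it. We also make no claim that the rate is optimal.

In outline, the proof resembles the work of Garofalo, Petrosyan and Smit Vega Garcia \cite{GPS} on the Signorini problem, which builds on that of Weiss \cite{Wei}. There an epiperimetric inequality turns a monotonicity formula into a differential inequality for the monotone quantity. The resulting decay makes the drift of the rescalings summable over all scales. The equation is never differentiated, so the scheme is suited to objects as rough as varifolds. We use a similar scheme twice.

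The first use is within one time slice. The monotone quantity is the length ratio, and the epiperimetric inequality comes from the integrality of the multiplicities. It shows that curves which leave a common center keep their directions across any number of scales. From this we deduce that an integral $1$-varifold of total curvature $\ve$ is a sum of a \emph{bounded} number of arcs, each geodesic up to an angle $C\ve$ (Theorem~\ref{T:arcs}). The role of integrality goes back to Allard and Almgren \cite{AA}. The induction resembles the arguments that bound the number of collisions of elastic particles \cite{Vas,BFK}.

The second use is for $F$, with Theorem~\ref{T:loj} in the role of the epiperimetric inequality. As in \cite{GPS,Wei}, we prove it by contradiction. In a fixed ball, Theorem~\ref{T:arcs} reduces the problem to finite dimensions. Outside the ball, curves may run far along a ray and then turn back, and the finite-dimensional model does not see this. We control these turns by a deformation of the model that opens the small angles between its rays. This is the source of the logarithm. Weak epiperimetric inequalities that still give uniqueness appear in \cite{CSV}, and gradient inequalities with a general modulus in \cite{Kur}.

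\subsection{Organization}
\begin{itemize}
\item Section~\ref{S:not} collects facts on slices, on analytic functions and on almost geodesic arcs.
\item Section~\ref{S:epi} describes a varifold in an annulus where its length ratio is pinched, and proves the decay estimate.
\item Section~\ref{S:arcs} contains the decomposition into arcs.
\item Section~\ref{S:loj} proves Theorem~\ref{T:loj}.
\item Section~\ref{S:final} proves Theorems~\ref{T:main} and~\ref{T:closed}.
\end{itemize}

\section{Notation and preliminaries}\label{S:not}

\subsection{Basic notation}
Let $V$ be an integral $1$-varifold in an open subset of $\R^d$, with weight $\mu$, multiplicity $\theta$ and unit tangent $T$. We always assume that it has a curvature $H\in L^1_{\rm loc}(\mu)$, which means that
\[
\int\dv_TX\,d\mu=-\int H\cdot X\,d\mu,\qquad \dv_TX=T\cdot D_TX,
\]
for compactly supported fields $X$. By Brakke's theorem \cite[Chapter~5]{Bra}, $H\perp T$ almost everywhere. A \emph{piece} of $V$ in a region is the restriction of $V$ to a relatively open and closed subset of $\spt\mu$ there. A piece again has curvature $H$ in the interior of the region. We write $|\gamma|$ for the multiplicity-one varifold of a curve $\gamma$.

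Given a center $p$, put $r=|x-p|$ and $\hat x=(x-p)/r$. Orient $T$ so that $\cos\alpha=T\cdot\hat x\ge0$, and write $T=\cos\alpha\,\hat x+\sin\alpha\,\nu$ with $\nu\perp\hat x$. Define
\[
N(r)=\sum_{\D B_r(p)}\theta,\qquad q(r)=\sum_{\D B_r(p)}\theta\cos\alpha,\qquad m(p,r)=\frac{\mu(B_r(p))}{r}.
\]
Thus $N(r)$ is an integer and $N(r)\ge q(r)$. A radius is \emph{generic} if it avoids the null set where one of the slicing statements in use fails.

\subsection{Known facts}
By the coarea formula, $r_\#(\cos\alpha\,\mu)=N\,dr$ and $r_\#(\cos^2\!\alpha\,\mu)=q\,dr$. Since $\sin^2\alpha\ge2\cos\alpha(1-\cos\alpha)$, it follows that
\begin{equation}\label{coarea}
r_\#(\sin^2\!\alpha\,\mu)\ge2(N-q)\,dr,\qquad r_\#\mu=q\,dr+r_\#(\sin^2\!\alpha\,\mu).
\end{equation}
For generic $a<b$ and smooth $X$, the first variation formula gives
\begin{equation}\label{div}
\sum_{\D B_b}\theta\,T\cdot X-\sum_{\D B_a}\theta\,T\cdot X=\int_{B_b\setminus B_a}(\dv_TX+H\cdot X)\,d\mu .
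\end{equation}
The choice $X=\hat x$ yields
\begin{equation}\label{q}
q(b)-q(a)=\int_{B_b\setminus B_a}\Big(\frac{\sin^2\alpha}{r}+H\cdot\hat x\Big)d\mu .
\end{equation}
Let $\mathcal K=\int_{B_b(p)}|H|\,d\mu$. Using also $X=x-p$, we get for $a<b$
\begin{equation}\label{mono}
|q(a)-m(p,a)|\le\mathcal K,\qquad m(p,a)\le m(p,b)+3\mathcal K,\qquad m(p,b)\ge2-3\mathcal K\ \text{ if }p\in\spt\mu .
\end{equation}
The last inequality follows from the second by approximating $p$ with points of density at least one. It implies that $\mu$ dominates $\mathcal H^1$ on $\spt\mu$. So, for a Lipschitz function $u$ and a compact set $A$,
\begin{equation}\label{image}
\mathcal L^1\big(u(A\cap\spt\mu)\big)\le\int_A|D_Tu|\,d\mu .
\end{equation}

Let $\tilde Z$ be a smooth $\R^d$-valued map on an open subset of the unit sphere, and let $Z$ be its tangential part. A direct computation gives
\begin{equation}\label{angular}
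\dv_T\big(rZ(\hat x)\big)=\sin^2\!\alpha\;\nu\cdot D_\nu Z=\sin^2\!\alpha\,\big(\nu\cdot D_\nu\tilde Z-\tilde Z\cdot\hat x\big).
\end{equation}

The next lemma is a variant of the proof of the \L ojasiewicz inequality by resolution of singularities; compare \cite{Fee}.

\begin{lemma}\label{L:res}
Let $f_1,\dots,f_k$ be real-analytic near $\xi_\infty\in\R^l$, let $\xi_j\to\xi_\infty$, and let $t_j\to0^+$. Along a subsequence there are $b>0$, integers $\lambda_i\ge0$ and vectors $v_j$ such that
\[
|v_j|\le t_j^{\,b},\qquad df_i(\xi_j)v_j=(\lambda_i+o(1))f_i(\xi_j).
\]
Moreover, $\lambda_i\ge1$ if $|f_i(\xi_j)|\le t_j^{\,c}$ for some $c>0$ and all large $j$.

The same holds if one of the functions has the form $f=g_0+\sum_a\sqrt{g_a}$, with $g_0,g_a$ analytic and $g_a(\xi_j)>0$.
\end{lemma}

\begin{proof}
Discard the $f_i$ that vanish identically. By Hironaka's theorem \cite[Section~4]{BM} there is a proper analytic map $\pi$ from a manifold onto a neighborhood of $\xi_\infty$ such that, near each point and in suitable coordinates $z$, every $f_i\circ\pi$ is a monomial times a nonvanishing function.

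Lift $\xi_j$ to points $z_j$. Along a subsequence they converge, and we use coordinates centered at the limit. We may assume that $\log|z_{j,a}|/\log t_j$ converges in $[0,\infty]$ for each index $a$. Let $I$ be the set of indices with positive limit, and put
\[
Y=\sum_{a\in I}z_a\D_{z_a},\qquad v_j=d\pi\,Y(z_j).
\]
Then $|v_j|\le t_j^b$ for some $b>0$. The formula for $df_i$ holds with $\lambda_i$ equal to the sum of the exponents of the $z_a$, $a\in I$, in the monomial of $f_i\circ\pi$. If $\lambda_i=0$, then $|f_i(\xi_j)|\ge t_j^{o(1)}$.

For the last statement add variables $\ell_a$, with values $\sqrt{g_a(\xi_j)}$, and use the functions $g_0+\sum\ell_a$ and $\ell_a^2-g_a$. The latter vanish at the points of the sequence, hence so do their derivatives along $v_j$. Thus the $\ell_a$-component of $v_j$ is the derivative of $\sqrt{g_a}$.
\end{proof}

\subsection{Almost geodesic arcs}\label{SS:arcs}
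Here and in Sections~\ref{S:epi} and~\ref{S:arcs}, $M$ is a smooth Riemannian manifold, isometrically embedded in $\R^d$ by Nash's theorem. We work in a fixed compact part of $M$, on which the constants may depend. For a varifold in $M$, the curvature $h$ in $M$ is the part of $H$ tangent to $M$. Thus $h\perp T$ and $|H|\le|h|+C$.

Let $r_p=\dist_M(p,\cdot)$. Fix $\ell>0$ so small that $r_p$ is smooth for $0<r_p<4\ell$, and that there
\begin{equation}\label{hess}
0.99\,\frac{|v^\perp|^2}{r_p}\le\Hess r_p(v,v)\le1.01\,\frac{|v^\perp|^2}{r_p},
\end{equation}
where $v^\perp$ is the part of $v$ orthogonal to $\nabla r_p$.

An \emph{arc} is a Lipschitz curve in $M$ of length at most $\ell$. It is \emph{$\eta$-straight} if its unit tangent is a.e.\ within $\eta$ of a unit field that is parallel along it. Subarcs inherit this property. The \emph{chord} of an arc is the short geodesic with the same endpoints.

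\begin{lemma}\label{L:straight}
If $\ell$ and $\eta$ are small, an $\eta$-straight arc that starts at $p$ satisfies $|T-\nabla r_p|\le C\eta$ a.e. Its length exceeds that of its chord by at most $C\eta^2$.
\end{lemma}

\begin{proof}
Along the arc, the covariant derivative of $r_p\nabla r_p$ is $T+O(r_p^2|T-\nabla r_p|)$. Integrating in a parallel frame gives $\sup|T-\nabla r_p|\le C\eta+C\ell^2\sup|T-\nabla r_p|$, and the last term can be absorbed. The difference of the lengths is $\int(1-T\cdot\nabla r_p)$.
\end{proof}

\section{An epiperimetric inequality in annuli}\label{S:epi}

Suppose for a moment that $H=0$ and that $N(r)=Q$ for all $r$. The Weiss-type energy $W(r)=m(p,r)-Q=q(r)-Q$ compares the length of $V$ in $B_r$ with that of the cone over its slice. By \eqref{coarea} and \eqref{q},
\[
W'(r)\ge\frac2r\,|W(r)|.
\]
This is the differential form of an epiperimetric inequality, and it makes $|W|$ decay as $r$ increases. We first show that $N$ is indeed constant where the length ratio is pinched. We then add the curvature terms.

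\begin{lemma}\label{L:graph}
Let $Q\ge1$ be an integer and let $\delta>0$ be small in terms of $Q$ and $d$. Suppose that $0\le a<b/100$, that $\int_{B_b(p)}|H|\,d\mu\le\delta$, and that $|m(p,r)-Q|\le2\delta$ for $a<r<b$. Then in $\{2a<r<b/2\}$ we have
\[
V=\sum_{i=1}^Q|\gamma_i|,\qquad \alpha\le C\sqrt\delta\quad\text{a.e.},
\]
where the $\gamma_i$ are Lipschitz curves with $|\gamma_i(r)-p|=r$.
\end{lemma}

\begin{proof}
By \eqref{mono} and \eqref{q}, $|q-Q|\le3\delta$ and $\int_{B_b\setminus B_a}r^{-1}\sin^2\alpha\,d\mu\le7\delta$. In particular $N\ge Q$. Call a generic radius \emph{good} if $N(r)=Q$, and \emph{bad} otherwise. At a good radius $\sin^2\alpha\le6\delta$ on the slice. By \eqref{coarea}, the measure $\Sigma=r_\#(\sin^2\!\alpha\,\mu)$ dominates Lebesgue measure on the bad radii. So these fill a fraction at most $C\delta$ of each interval $(r,2r)\subset(a,b)$.

\step{Step 1.} Let $r'<r''\le4r'$ be good and let $A$ be the closed annulus between them. Put $S=\int_A\sin\alpha\,d\mu$. By the Cauchy--Schwarz inequality, $S\le C\sqrt\delta\,r'$. By \eqref{image}, the $k$-th coordinate of $\hat x$ maps $A\cap\spt\mu$ onto a compact set $K_k$ of measure at most $S/r'$.

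Suppose $S>0$. Choose smooth functions $g_k$ with $g_k'=1$ on $K_k$ and $|g_k|\le2S/r'$, and let $\tilde Z=\sum_kg_k(\hat x_k)e_k$. By \eqref{angular}, the field $X=rZ(\hat x)$ satisfies $\dv_TX\ge\frac12\sin^2\alpha$ on $A\cap\spt\mu$. Also $|X|\le CS$ and $|T\cdot X|\le|X|\sin\alpha$. So \eqref{div} gives
\[
\int_A\sin^2\!\alpha\,d\mu\le C\sqrt\delta\,S\le C\sqrt\delta\,\Big(\mu(A)\int_A\sin^2\!\alpha\,d\mu\Big)^{1/2}.
\]
Using the second formula in \eqref{coarea} for $\mu(A)$ and absorbing, we obtain
\begin{equation}\label{Sigma}
\Sigma([r',r''])\le C\delta\,(r''-r').
\end{equation}
This is trivially true if $S=0$.

\step{Step 2.} The good radii are dense in $(2a,b/2)$. Otherwise take a maximal open interval without good radii. There $\Sigma$ dominates Lebesgue measure, and \eqref{Sigma} fails for good radii close to its endpoints. By density, \eqref{Sigma} gives $\Sigma\le C\delta\,dr$. Hence almost every radius in $(2a,b/2)$ is good, and $r_\#\mu$ is absolutely continuous there. Therefore $\alpha\le C\sqrt\delta$ holds $\mu$-a.e.

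\step{Step 3.} Let $r',r'',A$ be as in Step~1, with $r',r''\in(2a,b/2)$. Now $S\le C\sqrt\delta\,(r''-r')$. Cutting at values outside the sets $K_k$, we split $V$ in $A$ into finitely many pieces of diameter at most $C(r''-r')$. By \eqref{q}, the function $q$ of a piece changes by at most $8\delta$ from $r'$ to $r''$. At both radii it is within $3\delta$ of the integer $N$ of that piece. So each piece has equally many points, counted with multiplicity, on the two spheres.

The slice, as an unordered $Q$-tuple of points, is thus a Lipschitz function of $r$. Such a function on an interval has a Lipschitz selection \cite[Proposition~1.2]{DS}. This gives the curves $\gamma_i$.
\end{proof}

\begin{dfn}\label{D:system}
Let $s$ be a linear function on $\R^d$ with $|\nabla s|=1$, or the Euclidean distance from a point. A \emph{system} is a family of Lipschitz curves $\gamma_1,\dots,\gamma_Q\colon[a,b]\to M$ with $s(\gamma_i(t))=t$ and $|\gamma_i'|\le2$, such that $\sum|\gamma_i|$ has in $\{a<s<b\}$ a curvature $h$ in $M$ with $\int|h|\,d\mu\le\ve$. For $p\in M$ we define the \emph{tilt} and the \emph{directions}
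\[
A_p(s)^2=\sum_{i=1}^Q\big(1-T_i(s)\cdot\nabla r_p(\gamma_i(s))\big),\qquad \omega_i(s)=\frac{\exp_p^{-1}\gamma_i(s)}{r_p(\gamma_i(s))},
\]
where $T_i=\gamma_i'/|\gamma_i'|$.
\end{dfn}

If a subfamily does not meet the other curves over an open interval, it is a system on that interval.

\begin{lemma}[Decay of the tilt]\label{L:decay}
Consider a system and a point $p\in M$.
\begin{itemize}
\item[(i)] If $\ell/2\le r_p\le2\ell$ on the curves and $b-a\le1$, then $\sup A_p\le C(\inf A_p+\ve)$.
\item[(ii)] Let $s_0\le s_1\le s_2<b$ and $s_1\ge a$. Suppose that on $(s_1,b)$
\[
\tfrac12(s-s_0)\le r_p(\gamma_i(s))\le\tfrac{11}{10}(s-s_0)<4\ell,\qquad A_p(s)\le\psi\le\tfrac1{20}.
\]
Then on $(s_2,b)$ the function $A_p$ and the oscillation of each $\omega_i$ are at most
\[
C\psi\Big(\frac{s_1-s_0}{s_2-s_0}\Big)^{3/4}+C\ve .
\]
The quotient is read as $0$ if $s_1=s_0$.
\end{itemize}
\end{lemma}

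\begin{proof}
Test the first variation with $\chi(s)\nabla r_p$, where $\chi$ has compact support. This shows that $A_p^2$ agrees a.e.\ with a locally absolutely continuous function, and that
\[
(A_p^2)'=-\sum_i\big(\Hess r_p(T_i,T_i)+h\cdot\nabla r_p\big)|\gamma_i'| .
\]
Since $h\perp T_i$, the terms containing $h$ are bounded by $CA_pk$, where $k=\sum_i|h(\gamma_i)||\gamma_i'|$ and $\int k\le\ve$.

In case (i), \eqref{hess} gives $|(A_p^2)'|\le CA_p^2+CA_pk$, and Gronwall's inequality applies.

In case (ii), the angle $\alpha_i$ between $T_i$ and $\nabla r_p$ satisfies $\sin^2\alpha_i\ge1.99(1-\cos\alpha_i)$. Since $|\gamma_i'|\ge1$, we get
\[
(A_p^2)'\le-\frac{3}{2(s-s_0)}A_p^2+CA_pk .
\]
Therefore
\[
A_p(s)\le\psi\Big(\frac{s_1-s_0}{s-s_0}\Big)^{3/4}+C\int_{s_1}^s\Big(\frac{t-s_0}{s-s_0}\Big)^{3/4}k(t)\,dt .
\]
This bounds $A_p$. Since $|\omega_i'|\le CA_p/(s-s_0)$, an integration over $(s_2,b)$ bounds the oscillation of $\omega_i$.
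\end{proof}

\section{Decomposition into almost geodesic arcs}\label{S:arcs}

We say that $V$ is \emph{tame} in an open set if it coincides there with a sum of at most $C$ arcs, each of them $C\ve$-straight. The constant $C$ may grow from one statement to the next, but it never depends on $V$ or $\ve$.

\begin{theo}\label{T:arcs}
Let $O\Subset M$ be open, $K\subset O$ compact and $\Lambda>0$. There are $\ve_0>0$ and $C$ such that every integral $1$-varifold in $O$ with
\[
\mu(O)\le\Lambda,\qquad \int_O|h|\,d\mu\le\ve,\qquad 0<\ve\le\ve_0,
\]
is tame in a neighborhood of $K$.
\end{theo}

We begin with almost parallel curves. A \emph{bundle} is a system for which $s$ is linear, $|\gamma_i'-\nabla s|\le\delta_0$, and all the curves lie in a ball of radius $\delta_0$. Here $\delta_0$ is a small constant, depending on $\ell$ and on an upper bound for $Q$.

\begin{lemma}\label{L:bundle}
A bundle of $Q$ curves is a sum of at most $C(Q)$ arcs, each of them $C(Q)\ve$-straight.
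\end{lemma}

\begin{proof}
We use induction on $Q$. Say that the bundle \emph{splits} on an interval if it consists of two nonempty subfamilies that do not meet over the interior of the interval. On such an interval the induction hypothesis applies to both subfamilies.

Call $p\in M$ \emph{admissible} if $\ell/2\le r_p\le2\ell$ on the curves, and let
\[
\psi=\inf_{p\text{ admissible}}\ \sup_sA_p(s).
\]
Taking $p$ on the backward geodesic tangent to one of the curves shows that $\psi\le C\delta_0$. For admissible $p$, the covariant derivative of $\nabla r_p$ along $\gamma_i$ is $O(A_p)$. So each $\gamma_i$ is $C(\psi+\ve)$-straight. Let $K_0$ be a large constant, to be fixed in Step~2. If $\psi\le K_0\ve$ we are done, so assume $\psi>K_0\ve$.

Let $D(s)=\max_{i,k}|\gamma_i(s)-\gamma_k(s)|$. Let $s_0$ minimize $D$ on $[a,b]$, and put $\lambda=D(s_0)/\psi$.

\step{Step 1: the central part.} Suppose $\lambda>0$. Since $T_i=\nabla r_p(\gamma_i)+O(\psi)$ for some admissible $p$, and $\gamma_i'=T_i/(T_i\cdot\nabla s)$, we have
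\[
|(\gamma_i-\gamma_k)'|\le C\big(\psi+|\gamma_i-\gamma_k|\big).
\]
At any $s$, the points $\gamma_i(s)$ fall into two classes at distance at least $D(s)/Q\ge\psi\lambda/Q$. Hence the bundle splits on every interval of length $c\min(\lambda,1)$. It follows that $[a,b]\cap\{|s-s_0|\le K_0\lambda\}$ is a union of boundedly many intervals on which the bundle splits.

\step{Step 2: the outer parts.} We show that the bundle splits on $(s_0+K_0\lambda,b)$ if this interval is nonempty. The interval to the left of $s_0$ is handled by reversing $s$.

Let $p=\gamma_1(s_0)$ and $s\ge s_0+\lambda$. By Lemma~\ref{L:straight}, $T_i(s)$ is within $C\psi$ of the gradient of the distance from $\gamma_i(s_0)$. Moving this base point to $p$ changes the gradient by at most $CD(s_0)/(s-s_0)\le C\psi$. Thus $A_p(s)\le C\psi$. Also $r_p(\gamma_i(s))=(1+O(\delta_0))(s-s_0)$.

Apply Lemma~\ref{L:decay}(ii) with $s_1=s_0+\lambda$ and $s_2=s_0+K_0\lambda$. On $(s_2,b)$, the tilt $A_p$ and the oscillations of the $\omega_i$ are at most
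\[
\kappa=C\big(K_0^{-3/4}\psi+\ve\big)\le CK_0^{-3/4}\psi .
\]
Consider the union of the closures of the ranges of the $\omega_i$ on $(s_2,b)$. If it is disconnected, the bundle splits, since curves that meet have equal directions.

Otherwise the union has diameter at most $Q\kappa$. Let $\omega$ be one of its points. The point $p'=\exp_p(-\ell\omega)$ is admissible, and $\nabla r_{p'}=\nabla r_p$ on the geodesic leaving $p$ in the direction $\omega$. Hence $A_{p'}\le C\kappa$ on $(s_2,b)$. By Lemma~\ref{L:decay}(i),
\[
\psi\le\sup A_{p'}\le C(\kappa+\ve)\le CK_0^{-3/4}\psi,
\]
which is false for large $K_0$.

When $Q=1$ we have $\lambda=0$ and no splitting is possible. Step~2 then shows that $\psi\le K_0\ve$, and this starts the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:arcs}]
All balls are Euclidean, are centered on $M$, and lie over a fixed compact neighborhood of $K$ in $O$. By \eqref{mono} there is an integer $Q_0$ with $m\le Q_0$ for all small balls. Fix $\delta>0$ small in terms of $Q_0$ and $\delta_0$. Then fix $r_*,\ve_0\le\delta$ such that $\int_B|H|\,d\mu\le\delta/10$ for all balls $B$ of radius at most $r_*$.

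Tameness can be glued. Indeed, by the coarea formula, each interval $(r,3r/2)$ contains generic radii with $N\le2Q_0$. Cutting along a bounded number of such spheres adds a bounded number of arcs. So if $V$ is tame in boundedly many balls, it is tame in the union of the balls with half the radii. A ball and a concentric annulus that overlap in $\{r<|x-p|<3r/2\}$ are glued in the same way. It therefore suffices to prove the following for $Q=Q_0$.

\begin{clm}
For each integer $Q\in[0,Q_0]$ there is $c_Q>0$ such that, if $r\le r_*$ and $m(x,r)\le Q+\delta$, then $V$ is tame in $B_{c_Qr}(x)$.
\end{clm}

For $Q=0$, the last inequality in \eqref{mono} shows that $V$ vanishes in $B_{r/2}(x)$. Let $Q\ge1$ and assume the claim for $Q-1$. If $c$ is small, \eqref{mono} gives
\begin{equation}\label{upper}
m(y,r')\le Q+2\delta\qquad\text{for }|y-x|\le24cr,\quad r'\le r/2 .
\end{equation}
Call such a pair $(y,r')$ \emph{heavy} if $m(y,r')\ge Q-\delta$.

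\step{Step 1: if $(y,r')$ is not heavy, then $V$ is tame in $B_{c'r'}(y)$.} Let $c_1=e^{-2/\delta}$ and suppose that $m(y,c_1r')>Q-1+\delta$. By \eqref{mono}, for $c_1r'<t<r'$ we have $q(t)>Q-1$ and $m(y,t)\le Q-\delta/2$. Thus $N(t)\ge Q$ and, in the sense of measures,
\[
\frac{d}{dt}m(y,t)\ge\frac{N(t)-m(y,t)}{t}\ge\frac{\delta}{2t}.
\]
Integration gives $m(y,r')>Q$, a contradiction. So $m(y,c_1r')\le Q-1+\delta$, and the induction hypothesis applies.

\step{Step 2: if $0\le a\le cr$ and $|m(y,\cdot)-Q|\le2\delta$ on $(a,r/2)$, then $V$ is tame in $B_{r/8}(y)\setminus\overline B_{4a}(y)$.} By Lemma~\ref{L:graph}, $V$ is a system of $Q$ curves over $(2a,r/4)$, with $s$ the Euclidean distance from $y$. Since $r\le\delta$, its tilt satisfies $A_y\le C\sqrt\delta$. By Lemma~\ref{L:decay}(ii), with $s_0=0$ and $s_1=s_2=2a$, each direction $\omega_i$ oscillates by at most $C\sqrt\delta$.

Group the curves according to the components of the union of the closed ranges of the $\omega_i$. Different groups do not meet. In each group all tangents and directions are within $C\sqrt\delta$ of one unit vector $e$. Reparametrized by $e\cdot(z-y)$, where $z$ is the point on the curve, the group is a bundle over $(3a,r/6)$. Now apply Lemma~\ref{L:bundle}.

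\step{Step 3: the choice of center.} Put $x_0=x$ and $r_k=2^{-k}cr$. Given $x_k$, choose $x_{k+1}\in B_{8r_k}(x_k)$ such that $(x_{k+1},r_{k+1})$ is heavy, if such a point exists. All these points lie in $B_{16cr}(x)$.

Suppose that the process stops at $x_k$. By Step~1 and gluing, $V$ is tame in $B_{6r_k}(x_k)$. If $k=0$ we are done. If $k\ge1$, then $(x_k,r_k)$ is heavy. By \eqref{mono} and \eqref{upper}, Step~2 applies with $y=x_k$ and $a=r_k$. Gluing, we find that $V$ is tame in $B_{r/10}(x_k)\supset B_{cr}(x)$.

If the process does not stop, then $x_k\to y$. By \eqref{mono}, $m(y,\cdot)\ge Q-2\delta$ on $(0,r/2)$, and Step~2 applies with $a=0$. In all cases the claim holds with $c_Q=c$.
\end{proof}

\begin{lemma}\label{L:balance}
Suppose that $V$ is tame near a point $x$. Consider the arcs that have an endpoint at $x$. The unit tangents of their chords at $x$, oriented away from $x$, have a sum of size $O(\ve)$.
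\end{lemma}

\begin{proof}
The first variation formula with constant fields shows that $\sum_{\D B_r(x)}\theta T\to0$ as $r\to0$ through generic radii. An arc with an endpoint at $x$ crosses a small sphere once. By Lemma~\ref{L:straight}, applied from its other endpoint, its tangent there is within $C\ve+o(1)$ of that of the chord at $x$. An arc that passes through $x$ crosses twice, and its two contributions cancel up to $C\ve+o(1)$. The other arcs miss small spheres.
\end{proof}

\section{A \L ojasiewicz type inequality for the Gaussian length}\label{S:loj}

In this section the center is the origin. Applying \eqref{div} to $\rho X$, we get for generic $a<b$
\begin{equation}\label{wdiv}
\sum_{\D B_b}\theta\rho\,T\cdot X-\sum_{\D B_a}\theta\rho\,T\cdot X=\int_{B_b\setminus B_a}\big(\dv_TX-\tfrac12x\cdot X+\vf\cdot X\big)\rho\,d\mu .
\end{equation}
Formula \eqref{q} becomes
\begin{equation}\label{wq}
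q(a)-q(b)=\int_{B_b\setminus B_a}\Big(\Big(\frac r2-\frac1r\Big)\sin^2\!\alpha-\vf\cdot\hat x\Big)d\mu,\qquad|\vf\cdot\hat x|\le|\vf|\sin\alpha .
\end{equation}
The functional $F$ is the length in the analytic metric $g=\rho^2|dx|^2$. The curvature in this metric is $h=\rho^{-2}\vf$, and $\int|h|_g\,d\mu_g=\int|\vf|\,d\mu$.

\begin{proof}[Proof of Theorem~\ref{T:loj}]
If the theorem fails, there is a counterexample $V_j$, $\ve_j$ for each $\beta=1/j$. We shall find $c>0$ and a subsequence along which
\begin{equation}\label{goal}
|F(V_j)-\Theta|\le C\ve_j|\log\ve_j|^{-1-c}.
\end{equation}
For large $j$ this is a contradiction. We drop the index $j$ and pass to subsequences freely. Constants may depend on the subsequence but not on $j$.

\step{Step 1: the limit and the cutting radius.} By Allard's compactness theorem \cite{All}, $V_j$ converges to a shrinker $V_\infty$ in $\R^n$. By \eqref{wq}, the function $q$ of $V_\infty$ is nonincreasing for $r>\sqrt2$. Let $Q$ be the integer part of its limit. If $q>Q$ for all large $r$, then $N\ge Q+1$, so $N-q$ is eventually bounded below by a positive constant. Then \eqref{coarea} and \eqref{wq} force $q\to-\infty$, which is absurd. Hence there is $\bar R\ge10$ such that $V_\infty$ has $q=Q$ and $\alpha=0$ for $r>\bar R-1$.

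For $V_j$ it follows from \eqref{coarea} and \eqref{wq} that $q\to Q$ uniformly on $(\bar R,\bar R+1)$, and that $N-q\to0$ in $L^1$ there. Theorem~\ref{T:arcs}, for the metric $g$, shows that $V_j$ is tame near $\overline B_{\bar R+1}$. Choose a generic radius $R_0\in(\bar R,\bar R+1)$, depending on $j$, with $N(R_0)=Q$. Let
\[
p_i=R_0\omega_i,\qquad i=1,\dots,Q,
\]
be the points of the slice, repeated according to multiplicity. Let $T_i$ and $\alpha_i$ be the tangents and angles there. Put
\[
E=\int_{\{r>R_0\}}\sin^2\!\alpha\,\rho\,d\mu,\qquad\sigma=\ve+E+|F(V)-\Theta|,\qquad t=\frac1{|\log\sigma|}.
\]
By the convergence and the length bound, $E\to0$. Hence $\sigma\to0$.

Define $R_1<R_2$ by $\rho(R_1)=\sigma^{1/8}$ and $\rho(R_2)=\sigma^{7/4}$. Both are comparable to $t^{-1/2}$. Since $R^2\ge8|\log\sigma|$, we have $R_2+3<R$. Moreover,
\begin{equation}\label{tails}
\int_{\{r>R_2\}}\rho\,d\mu\le C\sigma^{3/2},\qquad\int_{B_{R_2+3}}|\vf|\,d\mu\le\sigma^{1/10}.
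\end{equation}

\step{Step 2: the tilt is small up to $R_1$.} We claim that, for every $\kappa\in(0,1/16]$,
\begin{equation}\label{tilt}
\sum_i(1-\cos\alpha_i)\le C_\kappa\sigma^{2-4\kappa},\qquad\int_{\{R_0<r<R_1\}}\sin^2\!\alpha\,d\mu\le C\sigma^{3/2}.
\end{equation}
Let $w=Q-q$, so that $w(R_0)=\sum_i(1-\cos\alpha_i)\ge0$. By \eqref{wq} and Young's inequality, for $r\ge R_0$,
\begin{equation}\label{dw}
dw\ge r_\#\Big[\Big((1-\kappa)\Big(\frac r2-\frac1r\Big)\sin^2\!\alpha-C_\kappa|\vf|^2\Big)\mu\Big].
\end{equation}
Define $R_\kappa\in(R_1,R_2)$ by $\rho(R_\kappa)=\sigma^{1-\kappa}$. On $(R_0,R_\kappa)$, \eqref{wq} gives
\[
|w-w(R_0)|\le C(R_\kappa E+\ve^2)/\rho(R_\kappa)\to0 .
\]
So $|w|<1$ there, and therefore $N\ge Q$ and $N-q\ge w$. Let $P(r)=(r\rho)^{2-2\kappa}$, and note that $\rho^2\le P\le C\rho$. By \eqref{coarea} and \eqref{dw},
\[
d(Pw)\ge-C_\kappa\,r_\#(|\vf|^2\rho\,\mu)\qquad\text{on }(R_0,R_\kappa).
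\]
Integrating up to $R_\kappa$ gives $Pw\le P(R_\kappa)+C_\kappa\ve^2\le C_\kappa\sigma^{2-4\kappa}$. At $R_0$ this is the first estimate in \eqref{tilt}. With $\kappa=1/16$ it also gives $w\le C\sigma^{3/2}$ on $(R_0,R_1)$. The second estimate now follows by integrating \eqref{dw} and using $w(R_0)\ge0$.

\step{Step 3: the exterior stays near the rays.} We claim that
\begin{equation}\label{confine}
\dist\big(\hat x,\{\omega_1,\dots,\omega_Q\}\big)\le C\sqrt t\qquad\text{for }x\in\spt\mu,\quad R_0\le|x|\le R_2+1 .
\end{equation}
If $Q=0$, this means that there are no such points.

Let $A=\{R_0\le r\le R_2+2\}$. Since $q\ge0$, \eqref{wq} and \eqref{tails} give $\int_Ar\sin^2\alpha\,d\mu\le C$. Use the Cauchy--Schwarz inequality with this bound for $r>R_1$, and with \eqref{tilt} for $r<R_1$. We obtain
\[
L:=\int_A\frac{\sin\alpha}{r}\,d\mu\le C(R_1\sigma^{3/2})^{1/2}+C(R_2R_1^{-3})^{1/2}\le C\sqrt t .
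\]
Let $u$ be the left side of \eqref{confine}, and suppose that $u(x)>L$ at a point $x$ as in \eqref{confine}. By \eqref{image}, some value $u_0\in(0,u(x))$ is not taken on $A\cap\spt\mu$. The part of $V$ in $A\cap\{u>u_0\}$ is then a piece $V'$ whose support contains $x$ and misses $\D B_{R_0}$. (If $Q=0$, let $V'$ be all of $V$ in $A$.) Extended by zero, $V'$ has curvature $H$ in $B_{R_2+2}$.

By \eqref{wq} and \eqref{tails}, both $q$ and $\int\sin^2\alpha$ are $O(\sigma^{1/10})$ for $V'$. By \eqref{coarea}, the length of $V'$ is $O(R_2\sigma^{1/10})$. Since $|H|\le|\vf|+r/2$, its total curvature is $O(R_2^2\sigma^{1/10})$. Both tend to zero, which contradicts the last inequality of \eqref{mono} in $B_1(x)$.

\step{Step 4: a finite-dimensional model.} In $B_{R_0}$ the varifold $V$ is a sum of boundedly many $C\ve$-straight arcs. We may take them so short that $\dist_g^2$ is analytic near their pairs of endpoints. Each of the $Q$ boundary points $p_i$ is the endpoint of one arc.

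Let $\xi$ be the list of the $p_i$ and of the distinct interior endpoints. We may assume that the incidence pattern does not depend on $j$ and that $\xi$ converges. With $G(r)=\int_r^\infty e^{-u^2/4}du$, define
\[
f(\xi)=\sum_{\text{arcs}}\dist_g(\text{endpoints})+\sum_{i=1}^QG(|p_i|).
\]
This is the Gaussian length of the chords together with $Q$ rays. We regard all the points in $\xi$, including the $p_i$, as free variables in $\R^n$.

Fix a generic radius $R_3\in(R_2,R_2+1)$ with $N(R_3)\le CR_2$. Apply \eqref{wdiv} on $B_{R_3}\setminus B_{R_0}$ with $X=y(r)\hat x$, where $y=-G/\rho$. We have $y'-ry/2=1$, $|y|\le C/r$ and $|y'|\le C/r^2$. Hence
\[
\dv_TX-\tfrac12x\cdot X=1+O(r^{-2}\sin^2\alpha),\qquad\Big|\int_{B_{R_3}\setminus B_{R_0}}\vf\cdot X\,\rho\,d\mu\Big|\le C\ve\sqrt E .
\]
By \eqref{tilt}, $\int_{\{r>R_0\}}r^{-2}\sin^2\!\alpha\,\rho\,d\mu\le C(\sigma^{3/2}+tE)$, and $q(R_0)=Q+O(\sigma^{3/2})$. Together with \eqref{tails}, this shows that the Gaussian length outside $B_{R_0}$ is $QG(R_0)+O(tE+\sigma^{3/2})$. Inside $B_{R_0}$ we use Lemma~\ref{L:straight}. Thus
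\begin{equation}\label{Ff}
|F(V)-f(\xi)|\le C(tE+\sigma^{3/2}).
\end{equation}

By Lemma~\ref{L:balance}, the gradient of $f$ with respect to an interior vertex is $O(\ve)$. By Lemma~\ref{L:straight}, its gradient with respect to $p_i$ is $\rho(R_0)(T_i-\omega_i)+O(\ve)$. Given a vector $v$, let $\dot\omega_i$ be the derivative of $p_i/|p_i|$ along $v$. Using \eqref{tilt} for the radial components, we get
\begin{equation}\label{df}
df(\xi)v=\rho(R_0)R_0\sum_iT_i\cdot\dot\omega_i+O\big((\ve+\sigma^{3/2})|v|\big).
\end{equation}

\step{Step 5: the model has almost the right length.} By \eqref{Ff}, $|f(\xi)-\Theta|\le C\sigma$. Apply Lemma~\ref{L:res} to $f-\Theta$, with $\sigma$ as the small parameter. We get $b\in(0,1/4]$ and vectors $v$ with $|v|\le\sigma^b$ and $|f-\Theta|\le2|df\,v|$. By \eqref{df} and \eqref{tilt}, $|df\,v|\le C_\kappa\sigma^{1-2\kappa}|v|$. Choosing $\kappa=b/4$ and writing $a=b/2$, we conclude that
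\begin{equation}\label{model}
|f(\xi)-\Theta|\le C\sigma^{1+a}.
\end{equation}

\step{Step 6: opening the angles.} We next show that, for some $c>0$,
\begin{equation}\label{Ebound}
E\le C\ve t^c+C\sigma^{1+a}.
\end{equation}
We may assume that $\log|\omega_i-\omega_k|/\log t$ converges in $[0,\infty]$ for all $i,k$. Put $i$ and $k$ in the same \emph{class} if the limit is positive. This is an equivalence relation.

Apply Lemma~\ref{L:res} again, now with $t$ as the small parameter. The functions are $f-\Theta$, the $|\omega_i-\omega_k|^2$, and the components of the $\omega_i-\omega_k$. We obtain $c\in(0,1/2)$ and new vectors $v$ with $|v|\le t^c$ and, by \eqref{model},
\begin{equation}\label{dfsmall}
|df\,v|\le C\sigma^{1+a}.
\end{equation}
For $i,k$ in the same class, they satisfy
\[
|\dot\omega_i-\dot\omega_k|\le C|\omega_i-\omega_k|,\qquad(\dot\omega_i-\dot\omega_k)\cdot(\omega_i-\omega_k)\ge\tfrac14|\omega_i-\omega_k|^2 .
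\]
After decreasing $c$, each class has diameter at most $t^c$. The $3t^c$-neighborhoods of different classes are disjoint for large $j$.

For a small fixed $\eta>0$, the map $\omega_i\mapsto\omega_i-\eta\dot\omega_i$ on a class has Lipschitz constant at most $1-\eta/8$. By Kirszbraun's theorem it extends to a map $\Psi$ on $\R^n$ with the same constant. Then $\tilde Z=(\mathrm{id}-\Psi)/\eta$ is uniformly Lipschitz and satisfies
\[
\tilde Z(\omega_i)=\dot\omega_i,\qquad\nu\cdot D_\nu\tilde Z\ge\tfrac18\quad\text{for all unit vectors }\nu .
\]
Mollification preserves the inequality and changes $\tilde Z(\omega_i)$ as little as we like, so we may treat $\tilde Z$ as smooth. On the $3t^c$-neighborhood of the class we have $|\tilde Z|\le Ct^c$.

Use this map near each class and put $X=rZ(\hat x)$. By \eqref{confine}, $X$ is defined near the part of $\spt\mu$ in $\{R_0\le r\le R_3\}$. There $x\cdot X=0$ and $|X|\le Crt^c$, and \eqref{angular} gives $\dv_TX\ge\frac1{16}\sin^2\alpha$.

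Insert $X$ in \eqref{wdiv}. The term on $\D B_{R_3}$ is $O(\sigma^{3/2})$. The term containing $\vf$ is $O(\ve t^c)$, since $\int r^2\rho\,d\mu\le C$. Therefore
\[
\frac1{16}\int_{B_{R_3}\setminus B_{R_0}}\sin^2\!\alpha\,\rho\,d\mu\le-\rho(R_0)R_0\sum_iT_i\cdot\dot\omega_i+C(\ve t^c+\sigma^{3/2}).
\]
Now \eqref{df}, \eqref{dfsmall} and \eqref{tails} give \eqref{Ebound}.

\step{Step 7: conclusion.} Combining \eqref{Ff}, \eqref{model} and \eqref{Ebound}, we find
\[
|F(V)-\Theta|\le C\ve t^{1+c}+C\sigma^{1+a}.
\]
Together with \eqref{Ebound} and the definition of $\sigma$, this gives $\sigma\le C\ve+C\sigma^{1+a}$. Hence $\ve\le\sigma\le C\ve$, and $t$ is comparable to $1/|\log\ve|$. This proves \eqref{goal}.
\end{proof}

\begin{rmrk}
Both logarithmic gains are needed. The factor $t$ in \eqref{Ff} alone would give the exponent $1$ in Theorem~\ref{T:loj}, and the factor $t^c$ in \eqref{Ebound} alone would give the exponent $c$. The argument of the next section requires an exponent greater than $1$.
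\end{rmrk}

\section{Uniqueness of tangent flows}\label{S:final}

In the rescaled variables, \eqref{brakke} takes the form
\begin{equation}\label{rescaled}
\int\zeta\rho\,d\nu_\tau\Big|_{\tau=\tau'}^{\tau''}\le\int_{\tau'}^{\tau''}\!\!\int\big(\D_\tau\zeta+\vf\cdot\nabla\zeta-\zeta|\vf|^2\big)\rho\,d\nu_\tau\,d\tau,\qquad\zeta\ge0 .
\end{equation}
This is the weighted form of Huisken's formula \cite{Hui,Ilm}. Fix $r_0$ with $B_{4r_0}(x_0)\subset U$ and put $R(\tau)=r_0e^{\tau/2}$. The localized monotonicity formula \cite{Ilm,Whi} also gives $\Lambda$ such that $\nu_\tau(B_r)\le\Lambda r$ for $1\le r\le2R(\tau)$ and all large $\tau$.

\begin{proof}[Proof of Theorem~\ref{T:main}]
\emph{Step 1: the monotone quantity.} Let $\chi\in C_c^\infty(B_2)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $B_1$. Put $\chi_\tau(x)=\chi(x/R(\tau))^2$ and
\[
\mathcal F(\tau)=\int\chi_\tau\rho\,d\nu_\tau+C_1e^{-2\tau},\qquad\ve(\tau)^2=\int_{B_{R(\tau)}}|\vf|^2\rho\,d\nu_\tau+e^{-2\tau}.
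\]
The derivatives of $\chi_\tau$ are supported where $\rho\le e^{-R(\tau)^2/4}$. So \eqref{rescaled} and Young's inequality give, for a suitable $C_1$ and large $\tau'<\tau''$,
\[
\mathcal F(\tau'')-\mathcal F(\tau')\le-\frac12\int_{\tau'}^{\tau''}\ve^2\,d\tau .
\]
Let $\Theta=\lim_{\tau\to\infty}\mathcal F(\tau)$ and $W(\tau)=\mathcal F(\tau)-\Theta$. Then $W$ is positive and decreases to zero.

\step{Step 2: integrability of $\ve$.} For a.e.\ large $\tau$ at which $\ve(\tau)$ is small, Theorem~\ref{T:loj} applies to $\nu_\tau$ in $B_{R(\tau)}$. The Gaussian length in this ball differs from $\mathcal F(\tau)$ by at most $Ce^{-2\tau}\le C\ve^2$. Hence $W\le2\ve|\log\ve|^{-1-\beta}$. Distinguishing the cases $\ve\ge\sqrt W$ and $\ve<\sqrt W$, we obtain for a.e.\ large $\tau$
\[
\ve\ge c\,W|\log W|^{1+\beta}.
\]
Since $W'\le-\ve^2/2$ a.e., it follows that
\[
\big(|\log W|^{-\beta}\big)'\le-c\,\ve,\qquad W'\le-c\,W^2\qquad\text{a.e.}
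\]
The function $W$ is monotone, so the singular part of its derivative has the favorable sign. Therefore
\begin{equation}\label{length}
W(\tau)\le\frac C\tau,\qquad\int_\tau^\infty\ve\le C|\log W(\tau)|^{-\beta}\le C(\log\tau)^{-\beta}.
\end{equation}

\step{Step 3: convergence.} Let $\zeta\in C^1_c(\R^n)$ with $0\le\zeta\le1$. By \eqref{rescaled}, both functions
\[
\int\zeta\rho\,d\nu_\tau+C_\zeta\int_\tau^\infty\ve,\qquad\int(\chi_\tau-\zeta)\rho\,d\nu_\tau+C_\zeta\int_\tau^\infty\ve
\]
are nonincreasing for large $\tau$. They are nonnegative, so they converge. Hence $\nu_\tau$ converges to a Radon measure $\nu_\infty$.

Each of the two functions lies above its limit, and their sum exceeds its limit by at most $W(\tau)+2C_\zeta\int_\tau^\infty\ve$. With \eqref{length} this gives the stated rate, since every $C^1_c$ function is a linear combination of functions $\zeta\rho$ of this kind. Finally, the slice at time $-1$ of a tangent flow is a limit of measures $\nu_{\tau_j}$ with $\tau_j\to\infty$, and it determines the tangent flow for negative times.

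\step{Step 4: ancient flows.} Here no cutoff is needed. Let $\ve^2=\int|\vf|^2\rho\,d\nu_\tau$, let $\Theta=\lim_{\tau\to-\infty}F(\nu_\tau)$, and let $W=\Theta-F(\nu_\tau)\ge0$. Then $W$ is nondecreasing and $W'\ge\ve^2$ a.e. On the interval where $W=0$ we have $\ve=0$ a.e. Where $W$ is positive and small, Theorem~\ref{T:loj} with $R=\infty$ gives $(|\log W|^{-\beta})'\ge c\,\ve$ a.e. So $\ve$ is integrable near $-\infty$. By \eqref{rescaled}, $\int\zeta\rho\,d\nu_\tau-C_\zeta\int_{-\infty}^\tau\ve$ is nonincreasing. It is bounded near $-\infty$, so it has a limit there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:closed}]
Suppose that the inequality fails for $V_j$, $\ve_j>0$ and $\beta=1/j$. (The case $\ve=0$ follows by letting $\ve\to0$.) Apply Theorem~\ref{T:arcs} with $K=O=M$. Let $f(\xi)$ be the total length of the chords, as a function of their distinct endpoints in analytic charts. By Lemmas~\ref{L:straight} and~\ref{L:balance},
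\[
|\mu_j(M)-f(\xi_j)|\le C\ve_j^2,\qquad|df(\xi_j)|\le C\ve_j .
\]
Along a subsequence, either $f(\xi_j)=L$, or Lemma~\ref{L:res} applies with $t_j=|f(\xi_j)-L|$ and gives $t_j\le C\ve_jt_j^b$. In both cases $|\mu_j(M)-L|\le C\ve_j^{1+c}$ for some $c>0$. This is a contradiction for large $j$.

Given a Brakke flow in $M$, let $L=\lim_{t\to\infty}\mu_t(M)$, $W=\mu_t(M)-L$ and $\ve^2=\int|h|^2d\mu_t$. Then $W'\le-\ve^2$ a.e. The inequality just proved gives $W^{1/(1+\beta)}\le C\ve$ for a.e.\ large $t$. Hence $(W^{\beta/(1+\beta)})'\le-c\,\ve$ a.e.\ where $W>0$, and $\ve$ is integrable near infinity. As in Step~3 above, $\mu_t$ converges. Choosing times at which $\ve\to0$ and applying Allard's compactness theorem, we see that the limit is the weight of a stationary integral varifold.
\end{proof}

\begin{thebibliography}{MNPS}

\bibitem[All]{All} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. (2) \textbf{95} (1972), 417--491.

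\bibitem[AA]{AA} W. K. Allard and F. J. Almgren, Jr., \emph{The structure of stationary one dimensional varifolds with positive density}, Invent. Math. \textbf{34} (1976), 83--97.

\bibitem[BM]{BM} E. Bierstone and P. D. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{67} (1988), 5--42.

\bibitem[Bra]{Bra} K. A. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton University Press, 1978.

\bibitem[BFK]{BFK} D. Burago, S. Ferleger, and A. Kononenko, \emph{Uniform estimates on the number of collisions in semi-dispersing billiards}, Ann. of Math. (2) \textbf{147} (1998), 695--708.

\bibitem[CS]{CS} O. Chodosh and F. Schulze, \emph{Uniqueness of asymptotically conical tangent flows}, Duke Math. J. \textbf{170} (2021).

\bibitem[CM]{CM} T. H. Colding and W. P. Minicozzi II, \emph{Uniqueness of blowups and \L ojasiewicz inequalities}, Ann. of Math. (2) \textbf{182} (2015), 221--285.

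\bibitem[CSV]{CSV} M. Colombo, L. Spolaor, and B. Velichkov, \emph{A logarithmic epiperimetric inequality for the obstacle problem}, Geom. Funct. Anal. \textbf{28} (2018), 1029--1061.

\bibitem[DS]{DS} C. De Lellis and E. Spadaro, \emph{$Q$-valued functions revisited}, Mem. Amer. Math. Soc. \textbf{211} (2011), no.~991.

\bibitem[FH1]{FH1} H. Fang and Y. Han, \emph{Uniqueness of tangent flows in mean curvature flow (I): smooth minimal cone}, arXiv:2611.22105.

\bibitem[FH2]{FH2} H. Fang and Y. Han, \emph{Uniqueness of tangent flows in mean curvature flow (II): cylinders over smooth minimal cones}, arXiv:2611.36928.

\bibitem[Fee]{Fee} P. M. N. Feehan, \emph{Resolution of singularities and geometric proofs of the \L ojasiewicz inequalities}, Geom. Topol. \textbf{23} (2019).

\bibitem[GPS]{GPS} N. Garofalo, A. Petrosyan, and M. Smit Vega Garcia, \emph{An epiperimetric inequality approach to the regularity of the free boundary in the Signorini problem with variable coefficients}, J. Math. Pures Appl. \textbf{105} (2016), 745--787.

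\bibitem[Hui]{Hui} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. \textbf{31} (1990), 285--299.

\bibitem[Ilm]{Ilm} T. Ilmanen, \emph{Singularities of mean curvature flow of surfaces}, preprint, 1995.

\bibitem[INS]{INS} T. Ilmanen, A. Neves, and F. Schulze, \emph{On short time existence for the planar network flow}, J. Differential Geom. \textbf{111} (2019), 39--89.

\bibitem[KT]{KT} L. Kim and Y. Tonegawa, \emph{Existence and regularity theorems of one-dimensional Brakke flows}, Interfaces Free Bound. \textbf{22} (2020).

\bibitem[Kur]{Kur} K. Kurdyka, \emph{On gradients of functions definable in o-minimal structures}, Ann. Inst. Fourier \textbf{48} (1998), 769--783.

\bibitem[MNPS]{MNPS} C. Mantegazza, M. Novaga, A. Pluda, and F. Schulze, \emph{Evolution of networks with multiple junctions}, Ast\'erisque \textbf{452} (2024).

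\bibitem[PP1]{PP1} A. Pluda and M. Pozzetta, \emph{On the uniqueness of nondegenerate blowups for the motion by curvature of networks}, Discrete Contin. Dyn. Syst. (2024).

\bibitem[PP2]{PP2} A. Pluda and M. Pozzetta, \emph{\L ojasiewicz--Simon inequalities for minimal networks: stability and convergence}, Math. Ann. \textbf{389} (2024).

\bibitem[Sch]{Sch} F. Schulze, \emph{Uniqueness of compact tangent flows in mean curvature flow}, J. Reine Angew. Math. \textbf{690} (2014), 163--172.

\bibitem[Sim]{Sim} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. (2) \textbf{118} (1983), 525--571.

\bibitem[Sun]{Sun} Q. Sun, \emph{Singularities of curve shortening flow with convex projections}, preprint, 2025.

\bibitem[TW]{TW} Y. Tonegawa and N. Wickramasekera, \emph{The blow up method for Brakke flows: networks near triple junctions}, Arch. Ration. Mech. Anal. \textbf{221} (2016), 1161--1222.

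\bibitem[Vas]{Vas} L. N. Vaserstein, \emph{On systems of particles with finite-range and/or repulsive interactions}, Comm. Math. Phys. \textbf{69} (1979), 31--56.

\bibitem[Wei]{Wei} G. S. Weiss, \emph{A homogeneity improvement approach to the obstacle problem}, Invent. Math. \textbf{138} (1999), 23--50.

\bibitem[Whi]{Whi} B. White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. \textbf{488} (1997), 1--35.

\end{thebibliography}

\end{document}
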